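\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\rr{\mathbb R}
\def\EE{\mathcal E}
\def\DD{\mathcal D}
\def\eps{\varepsilon}

\begin{document}

\title{Stability of heat kernel bounds by Lyapunov conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
Gaussian heat kernel bounds are known to survive a bounded perturbation of the Dirichlet form. The proofs rest on Nash, Poincar\'e or volume doubling inequalities. We show that stability holds with no assumption on the space: if two strongly local Dirichlet forms are comparable within a factor $\Lambda$, then their semigroups satisfy $\langle \tilde P_t f, g\rangle \geq \langle P_t f, g\rangle^{\Lambda}$ for all times and all nonnegative unit vectors $f,g$. The same is true for jump processes with comparable jump measures. The reason is that E.~B.~Davies' method, run with time dependent Lyapunov conditions, is exact. We deduce that the logarithm of the heat kernel, on and off the diagonal, is a rough isometry invariant of graphs and manifolds of bounded geometry. We also obtain two-sided bounds for non ultracontractive diffusions with measurable coefficients, for any potential whose Hessian is bounded from below.
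\end{abstract}

\bigskip

By a theorem of D.~G.~Aronson~\cite{aronson}, the heat kernel of an operator $\mathrm{div}(a\nabla)$ on $\rr^d$, with measurable and uniformly elliptic coefficients, satisfies
\begin{equation}\label{aronson}
c\, t^{-d/2} e^{-C|x-y|^2/t} \leq p_t(x,y) \leq C\, t^{-d/2} e^{-c|x-y|^2/t}.
\end{equation}
In other words, $t^{d/2}p_t(x,y)$ lies between two powers of the same quantity for the Laplacian.

More generally, let $(P_t)_{t\geq 0}$ be a symmetric Markov semigroup with Dirichlet form $\EE$ and reversible measure $\mu$. Which bounds on its kernel are preserved when $\EE$ and $\mu$ are replaced by comparable ones? This question has been answered one type of bound at a time, by finding equivalent inequalities which are visibly stable. Uniform on-diagonal bounds with a regular rate correspond to Nash inequalities \cite{cks,coulhon}. Two-sided Gaussian bounds correspond to volume doubling and Poincar\'e inequalities \cite{grigoryan91,saloff-imrn}, and their sub-Gaussian analogues require in addition cutoff Sobolev inequalities \cite{bb,bbk}. Non uniform bounds $p_t(x,x)\leq m(t,x)$ are characterised in \cite{bcs}, again under doubling assumptions.

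Much less is known without doubling. C.~Pittet and L.~Saloff-Coste~\cite{psc} proved that the decay of the return probability on a finitely generated group is stable, by a trace argument which uses transitivity. M.~Hino and J.~A.~Ram\'irez~\cite{hr} identified the limit of $t \log \langle P_t 1_A, 1_B\rangle$ as $t \to 0$ for general symmetric diffusions, and this limit is stable up to constants. On the other hand, some properties of the kernel, such as the Liouville property, are not stable~\cite{lyons}.

\smallskip

The operators $L=\Delta-\nabla U\cdot\nabla$ on $\rr^d$, with $d\mu=e^{-U}dx$, are basic examples for which doubling fails, and often ultracontractivity as well. Upper bounds on their kernels follow from weighted Nash or super-Poincar\'e inequalities \cite{wang02,bbgm}. F.~Bolley, A.~Guillin and X.~Wang~\cite{bgw} derived these inequalities from Lyapunov conditions, and combined them with the method of E.~B.~Davies~\cite{davies} to reach off-diagonal bounds. They assume that the Hessian of $U$ is bounded from below, together with pointwise conditions on $\nabla U$ and $\Delta U$. They do not consider lower bounds, and they ask for criteria on the generator leading to optimal estimates. Two-sided bounds have since been obtained for Schr\"odinger operators with confining potentials comparable to a radial profile \cite{chenwang,bk}, and for drifts with linear growth~\cite{mpz}.

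\bigskip

In this note we prove that the two ingredients of \cite{bgw}, Lyapunov conditions and Davies' weights, lose nothing once they are allowed to depend on time. This gives an answer to the stability question on every space: the semigroups of two comparable forms lie between powers of each other (Theorem~\ref{main}). The statement concerns lower as well as upper bounds and holds at all times. It involves no distance, dimension or volume growth, and no prior knowledge of the shape of the kernel. We then draw pointwise consequences, for diffusions in $\rr^d$ (Theorem~\ref{thm-rd}) and for roughly isometric graphs and manifolds (Theorem~\ref{thm-rough}).

\bigskip

We work on a locally compact separable metric space $E$, with a Radon measure $\mu$ of full support. Let $\EE$ be a regular Dirichlet form on $L^2(\mu)$, with domain $\DD$, generator $L$ and semigroup $(P_t)_{t\geq0}$; we refer to~\cite{fot} for the background. Elements of $\DD$ are taken quasi-continuous. The Beurling-Deny formula reads
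\begin{equation}\label{bd}
\EE(f,g)=\int d\Gamma(f,g)+\frac12\iint \big(f(x)-f(y)\big)\big(g(x)-g(y)\big)\,J(dx,dy)+\int fg\,d\kappa .
\end{equation}
Here the energy measure $\Gamma$ obeys the chain rule, $J$ is the symmetric jump measure and $\kappa$ is the killing measure. The form is strongly local if $J=0$ and $\kappa=0$. This is the case for $L=\Delta-\nabla U\cdot\nabla$, where $d\Gamma(f,g)=\nabla f\cdot\nabla g\,d\mu$. For bounded $\psi,h\in\DD$ we let
$$
Q(\psi,h)=\int h^2\,d\Gamma(\psi,\psi)+\iint h(x)h(y)\big(\cosh(\psi(x)-\psi(y))-1\big)\,J(dx,dy).
$$

\begin{definition}\label{defi}
Let $t>0$, and let $(\psi_s)_{0\leq s\leq t}$ be a bounded family in $L^\infty(\mu)$ which, as an $L^2(\mu)$-valued map, is continuous on $[0,t]$ and $C^1$ on $(0,t)$. It is a \emph{Lyapunov weight} for $\EE$ if, for all $s\in(0,t)$, we have $\psi_s\in\DD$ and
\begin{equation}\label{lyap}
\int h^2\,\partial_s\psi_s\,d\mu+Q(\psi_s,h)\leq\EE(h,h)
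\end{equation}
for all bounded nonnegative $h\in\DD$.
\end{definition}

For $L=\Delta-\nabla U\cdot\nabla$, inequality \eqref{lyap} follows by integration by parts from a Lyapunov condition of the usual kind, namely
$$
\frac{LW_s}{W_s}\leq-\big(\partial_s\psi_s+|\nabla\psi_s|^2\big)
$$
for some positive function $W_s$. Davies' original argument corresponds to $W_s=1$. Our starting point is that such weights compute the semigroup exactly.

\begin{proposition}\label{exact}
For all $t>0$ and all nonnegative $f,g\in L^1(\mu)\cap L^\infty(\mu)$,
$$
\langle P_tf,g\rangle=\inf_\psi\;\Vert e^{\psi_0}f\Vert_2\,\Vert e^{-\psi_t}g\Vert_2,
$$
where $\psi$ runs over the Lyapunov weights for $\EE$ on $[0,t]$.
\end{proposition}

\begin{remark}
Time dependent weights go back to \cite{aronson}, see also \cite[Chap.~12]{grigoryan-book}. Weights controlled by a form inequality, rather than pointwise, are used in \cite{msc}. The optimal choice will be $\psi=\frac12\log(v/u)$ and $W=\sqrt{uv}$, where $u$ and $v$ solve the forward and backward heat equations. This is a parabolic version of the supersolution construction of Hardy weights~\cite{dfp}. For diffusions, Proposition~\ref{exact} is also closely related to the dynamic and dual formulations of the Schr\"odinger problem \cite{cgp,gt}. To our knowledge, the following consequence has not been observed.
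\end{remark}

For nonnegative and nonzero $f,g\in L^2(\mu)$ we set
$$
F_t(f,g)=-\log\frac{\langle P_tf,g\rangle}{\Vert f\Vert_2\,\Vert g\Vert_2}\in[0,+\infty],
$$
and we write $F_t(A,B)$ for $F_t(1_A,1_B)$. Objects attached to a second form $\tilde\EE$ carry a tilde. Here is our main result.

\begin{theorem}\label{main}
Let $\EE$ and $\tilde\EE$ be regular Dirichlet forms on $L^2(\mu)$ with the same domain $\DD$. Assume that, for some $\Lambda\geq1$ and all $h\in\DD$,
\begin{equation}\label{hyp}
\tilde\EE(h,h)\leq\Lambda\,\EE(h,h),\qquad \Gamma(h,h)\leq\Lambda\,\tilde\Gamma(h,h),\qquad J\leq\Lambda\,\tilde J .
\end{equation}
Then $\tilde F_t(f,g)\leq\Lambda\,F_t(f,g)$ for all $t>0$ and all nonnegative nonzero $f,g\in L^2(\mu)$.

In particular, if the two forms are strongly local and $\Lambda^{-1}\EE\leq\tilde\EE\leq\Lambda\,\EE$, then
\begin{equation}\label{power}
\langle P_tf,g\rangle^{\Lambda}\leq\langle\tilde P_tf,g\rangle\leq\langle P_tf,g\rangle^{1/\Lambda}
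\end{equation}
for all $t>0$ and all nonnegative $f,g$ with $\Vert f\Vert_2=\Vert g\Vert_2=1$.
\end{theorem}

Applied to indicators of balls of the appropriate radius, \eqref{power} transfers Gaussian or sub-Gaussian bounds, in averaged form, directly from one operator to the other. The time and the reversible measure can be changed as well.

\begin{corollary}\label{coro}
Let $f,g\in L^2(\mu)$ be nonnegative and nonzero.

\smallskip
\noindent
{\rm (i)} For any regular Dirichlet form and all $s,t>0$,
\begin{equation}\label{time}
F_s(f,g)\leq\Big(\frac st\vee\frac ts\Big)\,F_t(f,g).
\end{equation}

\noindent
{\rm (ii)} Assume \eqref{hyp}, and the same conditions with the two forms exchanged. Let $\tilde\mu=w\mu$ with $w$ measurable and $\Lambda^{-1}\leq w\leq\Lambda$, and let $\tilde F$ be computed from $\tilde\EE$ acting on $L^2(\tilde\mu)$. Then there is a constant $C$, depending only on $\Lambda$, such that for all $t>0$
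$$
C^{-1}\big(1+F_t(f,g)\big)\leq1+\tilde F_t(f,g)\leq C\big(1+F_t(f,g)\big).
$$
\end{corollary}

Here $a\vee b=\max\{a,b\}$. For $s>t$, \eqref{time} is a continuous time counterpart of the Blakley-Dixon and Erd\H{o}s-Simonovits inequality proved by M.~Sa\u{g}lam~\cite{saglam}.

\begin{remark}\label{rem-sharp}
Theorem~\ref{main} is optimal in three respects.

The exponent $\Lambda$ is attained as $t\to0$ for the Laplacian on $\rr^d$, with $\tilde\EE=\EE/\Lambda$ and indicators of two balls at positive distance.

Powers cannot be replaced by multiplicative constants, even if time is rescaled. For the Dirichlet Laplacian in a planar wedge of angle $\theta<\pi$ and compactly supported $f,g$, the quantity $\langle P_tf,g\rangle$ decays like $t^{-1-\pi/\theta}$, and a constant matrix of coefficients changes the effective angle.

Finally, the condition on jump measures cannot be dropped. On $\mathbb Z$, the nearest neighbour kernel and the kernel $|x-y|^{-4}$ define comparable forms, but $p_1(0,n)$ decays faster than exponentially for the first one and polynomially for the second.
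\end{remark}

We now come back to $\rr^d$. Let $U$ be continuous, let $d\mu=e^{-U}dx$, and let $p_t$ be the heat kernel, with respect to $\mu$, of the closure of $\int|\nabla f|^2d\mu$ on smooth compactly supported functions. Let $w$ be a measurable function and $a$ a measurable field of symmetric matrices, with $\Lambda^{-1}\leq w\leq\Lambda$ and $\Lambda^{-1}I\leq a\leq\Lambda I$. We denote by $\tilde p_t$ the heat kernel, with respect to $w\mu$, of
$$
\tilde Lf=w^{-1}e^{U}\,\mathrm{div}\big(e^{-U}a\nabla f\big),
$$
defined in the same way from $\int \nabla f\cdot a\nabla f\,d\mu$. The choice $a=wI$ covers all bounded measurable perturbations of $U$. Let $r_t(x)$ be the largest $r\leq\sqrt t/2$ such that $U$ oscillates by at most $1$ on $B(x,2r)$, and let
$$
V_t(x)=\mu\big(B(x,r_t(x))\big),\qquad Z_t(x)=\int e^{-|x-z|^2/t}\,d\mu(z).
$$

\begin{theorem}\label{thm-rd}
Let $k_t(x,y)=\sqrt{V_t(x)V_t(y)}\;p_t(x,y)$ and $\tilde k_t(x,y)=\sqrt{V_t(x)V_t(y)}\;\tilde p_t(x,y)$. There are constants $c,C>0$, depending only on $d$ and $\Lambda$, with the following properties.

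\smallskip
\noindent
{\rm (i)} For every continuous $U$, all $t>0$ and all $x,y\in\rr^d$,
$$
c\,k_t(x,y)^{C}\leq\tilde k_t(x,y)\leq C\,k_t(x,y)^{c}.
$$

\noindent
{\rm (ii)} If $U$ is $C^2$ with Hessian bounded from below by $-K$, where $K\geq0$, then
$$
c\,G_t(x,y)^{C}\leq\tilde k_t(x,y)\leq C\,G_t(x,y)^{c},\qquad
G_t(x,y)=\frac{V_t(x)}{Z_t(x)}\,\frac{V_t(y)}{Z_t(y)}\,e^{-|x-y|^2/t},
$$
for all $x,y\in\rr^d$ and all $t>0$ such that $4Kt\leq1$.
\end{theorem}

For $U=0$, part (ii) is \eqref{aronson}, and for convex $U$ it holds at all times. The Hessian bound is the standing assumption of \cite{bgw}, and no condition on the growth of $U$ or of its derivatives is added to it.

\begin{example}\label{ex-alpha}
Let $U(x)=\langle x\rangle^\alpha$ with $\alpha>1$ and $\langle x\rangle=(1+|x|^2)^{1/2}$, which is the model case in \cite{bbgm,bgw}. Set
$$
\theta_t(x)=\min\big\{\langle x\rangle^\alpha,\;t\langle x\rangle^{2\alpha-2}\big\},\qquad\Theta=\frac{|x-y|^2}{t}+\theta_t(x)+\theta_t(y).
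$$
Then, for $0<t\leq1$ and with constants depending on $d,\Lambda$ and $\alpha$,
$$
c\,t^{-d/2}e^{-C\Theta}\leq e^{-(U(x)+U(y))/2}\,\tilde p_t(x,y)\leq C\,t^{-d/2}e^{-c\Theta}.
$$
This has the shape found in \cite{chenwang} for Schr\"odinger operators. For $\beta\geq0$ we have $e^{-c\theta_t(x)}\leq C\,t^{-\beta/(2\alpha-2)}\langle x\rangle^{-\beta}$, so it gives the weights and the powers of $t$ obtained in \cite{bgw}. The constants in the exponents are not sharp, as must be expected with measurable coefficients. In particular the estimate does not by itself show ultracontractivity for $\alpha>2$.
\end{example}

The two semigroups need not even live on the same space. By a \emph{space of bounded geometry} we mean one of the following:
\begin{itemize}
\item a connected graph with bounded degrees, with its graph distance, its counting measure and the continuous time walk which crosses each edge at rate $1$;
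\item a complete connected Riemannian manifold, with its Laplace-Beltrami operator, whose Ricci curvature is bounded from below and whose unit balls have volume bounded away from $0$.
\end{itemize}
A map $\phi:X\to\tilde X$ is a \emph{rough isometry} if, for some $\ell\geq1$, its image is $\ell$-dense and
$$
\ell^{-1}d(x,y)-\ell\leq\tilde d(\phi(x),\phi(y))\leq\ell\,d(x,y)+\ell,\qquad x,y\in X.
$$

\begin{theorem}\label{thm-rough}
Let $\phi:X\to\tilde X$ be a rough isometry between two spaces of bounded geometry, with heat kernels $p_t$ and $\tilde p_t$. There is a constant $C$ such that
$$
C^{-1}\big(1+|\log p_t(x,y)|\big)\leq1+\big|\log\tilde p_t(\phi(x),\phi(y))\big|\leq C\big(1+|\log p_t(x,y)|\big)
$$
for all $x,y\in X$ and all $t\geq1\vee d(x,y)$.
\end{theorem}

Some restriction on $t$ is needed, since far away the kernel has Poisson tails on a graph and Gaussian tails on a manifold.

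\begin{example}\label{ex-groups}
On any finitely generated group, the order of magnitude of $1+|\log p_t(e,x)|$, for $t\geq1\vee|x|$, does not depend on the finite symmetric generating set. It is shared by the heat kernel of the universal cover of any compact manifold with this fundamental group. For $x=e$ the theorem of \cite{psc} is more precise when the decay is polynomial, but we know of no earlier general result for $x\neq e$. Transitivity plays no role either. For instance, on graphs with bounded degrees, a behaviour $p_t(x,x)=\exp(-t^{\gamma+o(1)})$ with $\gamma>0$ at one given vertex is preserved by rough isometries.
\end{example}

\bigskip

We now turn to the proofs.

\medskip

\noindent
{\bf Notation.} Unless another measure is indicated, $\Vert\cdot\Vert_p$ and $\langle\cdot,\cdot\rangle$ refer to $\mu$. We write $\Gamma(h)$ for $\Gamma(h,h)$, and $h_x$ for $h(x)$ under double integrals. The relation $A\asymp B$ means that $cB\leq A\leq CB$, for positive constants $c,C$ whose values may change at each occurrence.

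\bigskip

\noindent
{\bf Proof of Proposition \ref{exact}.} Let $u_s=P_sf$ and $v_s=P_{t-s}g$ for $0\leq s\leq t$. These functions are nonnegative and uniformly bounded. They are continuous on $[0,t]$ and $C^1$ on $(0,t)$ with values in $L^2(\mu)$, and they belong to the domain of $L$ for $0<s<t$. We recall that the bounded elements of $\DD$ form an algebra, which is stable under composition with $C^1$ maps vanishing at $0$.

\medskip

{\bf 1. Every weight gives an upper bound.} If $\psi,h\in\DD$ are bounded, then $e^{\pm\psi}h\in\DD$, and \eqref{bd} and the chain rule give
\begin{equation}\label{twist}
\EE(e^{\psi}h,e^{-\psi}h)=\EE(h,h)-Q(\psi,h).
\end{equation}
Let $\psi$ be a Lyapunov weight, let $h_s=e^{\psi_s}u_s$ and let $y(s)=\Vert h_s\Vert_2^2$. Since $u$ and $\psi$ are uniformly bounded, $y$ is continuous on $[0,t]$ and differentiable on $(0,t)$. Moreover
$$
\frac12\,y'(s)=\int h_s^2\,\partial_s\psi_s\,d\mu-\EE(e^{2\psi_s}u_s,u_s)=\int h_s^2\,\partial_s\psi_s\,d\mu+Q(\psi_s,h_s)-\EE(h_s,h_s)\leq0
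$$
by \eqref{twist} and \eqref{lyap}. Hence
\begin{equation}\label{upper}
\langle P_tf,g\rangle\leq\Vert e^{\psi_t}P_tf\Vert_2\,\Vert e^{-\psi_t}g\Vert_2\leq\Vert e^{\psi_0}f\Vert_2\,\Vert e^{-\psi_t}g\Vert_2.
\end{equation}

\medskip

{\bf 2. A family of Lyapunov weights.} For $\eps>0$ we let $\bar u=u+\eps$, $\bar v=v+\eps$ and
$$
\psi=\frac12\log\frac{\bar v}{\bar u},\qquad\sigma=\frac12\log\frac{\bar u\,\bar v}{\eps^2}\cdot
$$
These are combinations of $\log(1+u/\eps)$ and $\log(1+v/\eps)$, so they have the regularity required in Definition~\ref{defi}. We fix $s\in(0,t)$ and drop it from the notation. As $\partial_s\psi=-\frac12(Lu/\bar u+Lv/\bar v)$, any bounded nonnegative $h\in\DD$ satisfies
\begin{equation}\label{dspsi}
\int h^2\,\partial_s\psi\,d\mu=\frac12\,\EE\Big(u,\frac{h^2}{\bar u}\Big)+\frac12\,\EE\Big(v,\frac{h^2}{\bar v}\Big).
\end{equation}
We bound the three parts of the right-hand side given by \eqref{bd}.

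Since $\log(\bar u/\eps)=\sigma-\psi$ and $\log(\bar v/\eps)=\sigma+\psi$, the chain rule shows that the strongly local part is the total mass of
$$
2h\,d\Gamma(\sigma,h)-h^2\,d\Gamma(\sigma)-h^2\,d\Gamma(\psi).
$$
By the Cauchy-Schwarz inequality, this measure is at most $d\Gamma(h)-h^2\,d\Gamma(\psi)$.

The jump part is the integral, against $\frac12J$, of
$$
h_x^2+h_y^2-\frac12\Big(h_x^2\,\frac{\bar u_y}{\bar u_x}+h_y^2\,\frac{\bar v_x}{\bar v_y}\Big)-\frac12\Big(h_x^2\,\frac{\bar v_y}{\bar v_x}+h_y^2\,\frac{\bar u_x}{\bar u_y}\Big).
$$
By the arithmetic-geometric mean inequality in each bracket, this is at most
$$
h_x^2+h_y^2-h_xh_y\big(e^{\psi_x-\psi_y}+e^{\psi_y-\psi_x}\big)=(h_x-h_y)^2-2h_xh_y\big(\cosh(\psi_x-\psi_y)-1\big).
$$

The killing part is $\frac12\int h^2(u/\bar u+v/\bar v)\,d\kappa$, which is at most $\int h^2d\kappa$.

Adding the three bounds, we find that \eqref{dspsi} is at most $\EE(h,h)-Q(\psi,h)$. Hence $\psi$ is a Lyapunov weight.

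\medskip

{\bf 3. Conclusion.} For this weight
$$
\Vert e^{\psi_0}f\Vert_2^2=\int f^2\,\frac{P_tg+\eps}{f+\eps}\,d\mu\leq\int f\,(P_tg+\eps)\,d\mu=\langle P_tf,g\rangle+\eps\Vert f\Vert_1.
$$
In the same way $\Vert e^{-\psi_t}g\Vert_2^2\leq\langle P_tf,g\rangle+\eps\Vert g\Vert_1$. Letting $\eps$ go to $0$ shows that \eqref{upper} is optimal. \hfill$\Box$

\bigskip

\noindent
{\bf Proof of Theorem \ref{main}.} By the closed graph theorem the two forms define equivalent norms on $\DD$, so they have the same quasi-continuous functions. By density and homogeneity we may assume that $f,g\in L^1(\mu)\cap L^\infty(\mu)$ and $\Vert f\Vert_2=\Vert g\Vert_2=1$.

Let $\psi$ be a Lyapunov weight for $\tilde\EE$. We claim that $\psi/\Lambda$ is a Lyapunov weight for $\EE$. Indeed $\cosh(z/\Lambda)-1\leq\Lambda^{-2}(\cosh z-1)$ for all real $z$. Hence, for bounded nonnegative $h \in \DD$, the last two conditions in \eqref{hyp} give
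$$
Q(\psi_s/\Lambda,h)\leq\Lambda^{-2}\,Q(\psi_s,h)\leq\Lambda^{-1}\,\tilde Q(\psi_s,h).
$$
Therefore, by \eqref{lyap} for $\tilde\EE$ and the first condition in \eqref{hyp},
$$
\int h^2\,\frac{\partial_s\psi_s}{\Lambda}\,d\mu+Q(\psi_s/\Lambda,h)\leq\frac1\Lambda\Big(\int h^2\,\partial_s\psi_s\,d\mu+\tilde Q(\psi_s,h)\Big)\leq\frac1\Lambda\,\tilde\EE(h,h)\leq\EE(h,h).
$$

We now apply \eqref{upper} to $\psi/\Lambda$, and then Jensen's inequality to the probability measures $f^2\mu$ and $g^2\mu$:
$$
\langle P_tf,g\rangle\leq\Vert e^{\psi_0/\Lambda}f\Vert_2\,\Vert e^{-\psi_t/\Lambda}g\Vert_2\leq\Big(\Vert e^{\psi_0}f\Vert_2\,\Vert e^{-\psi_t}g\Vert_2\Big)^{1/\Lambda}.
$$
By Proposition~\ref{exact} for $\tilde\EE$, the infimum of the right-hand side over $\psi$ is $\langle\tilde P_tf,g\rangle^{1/\Lambda}$. This proves the first assertion.

By the domination principle of Y.~Le~Jan and U.~Mosco (see \cite{mosco}), an inequality $\EE\leq\Lambda\tilde\EE$ between strongly local regular forms implies $\Gamma(h)\leq\Lambda\tilde\Gamma(h)$ for all $h \in \DD$. Under the assumptions of \eqref{power}, condition \eqref{hyp} therefore holds in both directions, and \eqref{power} follows. \hfill$\Box$

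\bigskip

\noindent
{\bf Proof of Corollary \ref{coro}.} Part (i) is Theorem~\ref{main} for $\tilde\EE=(s/t)\,\EE$.

For part (ii), Theorem~\ref{main} allows us to assume that $\tilde\EE=\EE$. Let $(X_r)$ be the Hunt process of $\EE$ on $L^2(\mu)$, and let $A_r=\int_0^rw(X_\tau)\,d\tau$. The process of $\EE$ on $L^2(w\mu)$ is $X$, time changed by the inverse of $A$ \cite[Th.~6.2.1]{fot}. Up to the lifetime we have $r/\Lambda\leq A_r\leq\Lambda r$. Hence, for almost every $x$,
$$
\int_t^{2t}\tilde P_sf(x)\,ds=\mathbb E_x\int_0^\infty f(X_r)\,w(X_r)\,1_{\{t\leq A_r\leq2t\}}\,dr\leq\Lambda\int_{t/\Lambda}^{2\Lambda t}P_rf(x)\,dr.
$$
We integrate against $g\,w\,d\mu$ and divide by the product of the $L^2(w\mu)$ norms of $f$ and $g$, which is at least $\Lambda^{-1}\Vert f\Vert_2\Vert g\Vert_2$. This gives
$$
\int_t^{2t}e^{-\tilde F_s}\,ds\leq\Lambda^3\int_{t/\Lambda}^{2\Lambda t}e^{-F_r}\,dr.
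$$
By (i), $\tilde F_s\leq2\tilde F_t$ on the left and $F_r\geq F_t/(2\Lambda)$ on the right. Thus $e^{-2\tilde F_t}\leq2\Lambda^4e^{-F_t/(2\Lambda)}$, that is,
$$
F_t\leq4\Lambda\,\tilde F_t+2\Lambda\log(2\Lambda^4).
$$
Exchanging $\mu$ and $w\mu$ gives the reverse bound. \hfill$\Box$

\bigskip

\noindent
{\bf Proof of Theorem \ref{thm-rd}.} We fix $t,x,y$ and let $A=B(x,r_t(x))$ and $B=B(y,r_t(y))$.

\medskip

{\bf 1. From averages to pointwise bounds.} Let $r=r_t(x)$. On $B(x,2r)$ the functions $e^{U(x)-U}w$ and the matrices $e^{U(x)-U}a$ are bounded above and below by constants depending only on $\Lambda$. Moser's parabolic Harnack inequality (see \cite{saloff-jdg} for the version with a density) thus applies there. It states that a nonnegative solution of $\partial_su=\tilde Lu$ on $(0,\infty)\times B(x,2r)$ satisfies
$$
u(s,z)\leq C\,u(s+r^2/2,z'),\qquad s\geq r^2,\quad z,z'\in B(x,r),
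$$
with $C=C(d,\Lambda)$. We use it in each variable of the kernel. With $\tau=(r_t(x)^2+r_t(y)^2)/2\leq t/4$, we obtain
$$
c\,\tilde p_{t-\tau}(x',y')\leq\tilde p_t(x,y)\leq C\,\tilde p_{t+\tau}(x',y'),\qquad x'\in A,\quad y'\in B.
$$
Now $e^{-\tilde F_s(A,B)}$ is $\sqrt{\tilde\mu(A)\tilde\mu(B)}$ times the mean of $\tilde p_s$ over $A\times B$, where $\tilde \mu = w \mu$. Averaging and using \eqref{time}, we get
\begin{equation}\label{pointwise}
c\,e^{-\frac43\tilde F_t(A,B)}\leq\tilde k_t(x,y)\leq C\,e^{-\frac45\tilde F_t(A,B)}.
\end{equation}
The same holds without tildes, and $1+\tilde F_t(A,B)\asymp1+F_t(A,B)$ by Corollary~\ref{coro}. This proves (i).

For (ii), let $D_x=\log(Z_t(x)/\mu(A))$ and $D_y=\log(Z_t(y)/\mu(B))$, which are at least $-1/4$. By \eqref{pointwise} it is enough to show that the unperturbed semigroup satisfies
\begin{equation}\label{liyau}
1+F_t(A,B)\asymp1+\frac{|x-y|^2}{t}+D_x+D_y.
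\end{equation}
We use three known facts. First, $P_s1=1$ under the Hessian bound. Second, F.-Y.~Wang's Harnack inequality~\cite{wang97} gives
\begin{equation}\label{harnack}
\big(P_sf(z)\big)^2\leq P_s(f^2)(z')\,e^{|z-z'|^2/s}\qquad\text{if }2Ks\leq1 .
\end{equation}
Indeed its exponent is $K|z-z'|^2/(1-e^{-2Ks})$, read as $|z-z'|^2/(2s)$ when $K=0$. Third, the integrated maximum principle \cite[Chap.~12]{grigoryan-book} gives
\begin{equation}\label{imp}
\int(P_s1_A)^2(z)\,e^{d(z,A)^2/(2s)}\,d\mu(z)\leq\mu(A).
\end{equation}

\medskip

{\bf 2. Lower bound in \eqref{liyau}.} The use of \eqref{harnack} for this purpose is classical, see for instance \cite{tamanini}. If $x'\in A$, then $|x'-z|^2\leq2|x-z|^2+t/2$. Hence \eqref{harnack} at time $2t$ gives
$$
\big(P_{2t}1_A(x')\big)^2\,e^{-|x-z|^2/t}\leq e^{1/4}\,P_{2t}1_A(z).
$$
Integrating in $z$ shows that $Z_t(x)$ is finite and that $P_{2t}1_A\leq e^{1/8-D_x/2}$ on $A$. So $F_{2t}(A,A)\geq D_x/2-1/8$, and $F_t(A,A)\geq D_x/4-1/16$ by \eqref{time}. The same holds for $B$. Since $P_t$ is a nonnegative operator on $L^2(\mu)$,
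$$
F_t(A,B)\geq\frac12\big(F_t(A,A)+F_t(B,B)\big)\geq\frac{D_x+D_y}{8}-\frac1{16}\cdot
$$
Moreover \eqref{imp} and the Cauchy-Schwarz inequality give
$$
F_t(A,B)\geq\frac{d(A,B)^2}{4t}\geq\frac{|x-y|^2}{8t}-\frac14\cdot
$$
The lower bound in \eqref{liyau} follows.

\medskip

{\bf 3. Upper bound in \eqref{liyau}.} On the diagonal we argue in the spirit of \cite{cg}. Let $u=P_{t/8}1_A$ and $q(z)=|x-z|^2/t$. Since $2q(z)\leq4\,d(z,A)^2/t+1$, inequality \eqref{imp} gives $\int u^2e^{2q}d\mu\leq e\,\mu(A)$. Also $\int u^2d\mu=\mu(A)\,e^{-F_{t/4}(A,A)}$. By H\"older's inequality
$$
\mu(A)=\int u\,d\mu\leq\Big(\int u^2d\mu\Big)^{1/4}\Big(\int u^2e^{2q}d\mu\Big)^{1/4}Z_t(x)^{1/2}.
$$
Thus $F_{t/4}(A,A)\leq2D_x+1$, and $F_t(A,A)\leq8D_x+4$ by \eqref{time}. The same holds for $B$.

Now let $\delta=(|x-y|+\sqrt t)^2/t$. By \eqref{harnack}, $P_t1_A(y')\geq e^{-\delta}(P_t1_A(x'))^2$ for all $x'\in A$ and $y'\in B$. The mean of $P_t1_A$ over $A$ is $e^{-F_t(A,A)}$, so Jensen's inequality gives
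$$
\langle P_t1_A,1_B\rangle\geq\mu(B)\,e^{-\delta-2F_t(A,A)}.
$$
We multiply this bound by the one with $A$ and $B$ exchanged, and obtain
$$
F_t(A,B)\leq\delta+F_t(A,A)+F_t(B,B)\leq\frac{2|x-y|^2}{t}+8(D_x+D_y)+10.
$$
This proves \eqref{liyau}, and the theorem. \hfill$\Box$

\begin{remark}
Steps 2 and 3 use neither the dimension nor the precise radii of $A$ and $B$. Hence \eqref{liyau} holds, with numerical constants, on any complete weighted manifold whose Bakry-\'Emery curvature is at least $-K$, for $4Kt\leq1$ and any two balls of radii at most $\sqrt t/2$. By Corollary~\ref{coro} it persists under measurable perturbations, with constants depending only on $\Lambda$. This is a dimension-free, averaged form of \eqref{aronson}.
\end{remark}

\medskip

\noindent
{\bf Proof of Example \ref{ex-alpha}.} The function $U$ is convex. Write $r=r_t(x)$ and $\theta=\theta_t(x)$. For $t\leq1$ we have $r\asymp\min\{\sqrt t,\langle x\rangle^{1-\alpha}\}$. Hence
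\begin{equation}\label{rt}
V_t(x)\asymp r^de^{-U(x)},\qquad1\leq t/r^2\leq C(1+\theta)^2.
\end{equation}
The bounds $U(z)\geq0$ and $U(z)\geq U(x)+\nabla U(x)\cdot(z-x)$ give $Z_t(x)\leq C\,t^{d/2}e^{-U(x)+C\theta}$.

For a lower bound, let $|x|\geq1$ and $x'=(1-\eta\,\theta\langle x\rangle^{-\alpha})\,x$ with $0<\eta\leq1/2$. Then $|x-x'|^2/t\leq\eta^2\theta$ and $U(x)-U(x')\geq c\,\eta\,\theta$, with $c$ independent of $\eta$. The oscillation of $U$ on $B(x',r)$ is bounded. Integrating over this ball, for a small fixed $\eta$, gives $Z_t(x)\geq c\,r^de^{-U(x)+c\theta}$. This also holds for $|x|\leq1$, where $\theta$ is bounded.

It follows that $1+\log(Z_t(x)/V_t(x))\asymp1+\theta$. We insert this in Theorem~\ref{thm-rd}~(ii), and use \eqref{rt} to replace $r^{-d/2}$ by $t^{-d/4}$, the powers of $1+\theta$ being absorbed by the exponential. \hfill$\Box$

\bigskip

\noindent
{\bf Proof of Theorem \ref{thm-rough}.} We use the following properties of a space of bounded geometry. They are elementary on graphs. On manifolds they follow from volume comparison and the Li-Yau estimates \cite{liyau,saloff-jdg}. The semigroup is conservative. For each $R\geq1$, open balls with radius between $1/2$ and $R$ have measure between $1/C_R$ and $C_R$, and
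\begin{align}
p_t(x,y)&\leq C_R\,p_{t+1/2}(x',y')&&\text{if }t\geq1/2\text{ and }d(x,x')\vee d(y,y')\leq R,\label{loc1}\\
p_t(x,y)&\geq e^{-C_Rt}&&\text{if }t\geq1\text{ and }d(x,y)\leq Rt.\label{loc2}
\end{align}
On a manifold we also have $p_1(x,y)\leq Ce^{-d(x,y)^2/5}$.

For $t\geq1$ we set $\Phi_t=1+\min\{F_t,t\}$. All comparisons between functions $\Phi$ below are uniform in $t\geq1$ and in the arguments $f,g$.

\medskip

{\bf 1. Reduction to bounded generators.} Given a conservative symmetric Markov semigroup $P$, let $P^\sharp_t=e^{t(P_1-I)}$. Its form $\EE^\sharp(h,h)=\langle h-P_1h,h\rangle$ is of pure jump type, with jump measure $\mu(dx)P_1(x,dy)$ off the diagonal. By the spectral theorem $\EE^\sharp\leq\EE$. We have
$$
e^{-F^\sharp_t}=\sum_{n\geq0}e^{-t}\,\frac{t^n}{n!}\,e^{-F_n},
$$
where every $F_n$ is nonnegative. By \eqref{time}, $F_t/2\leq F_n\leq2F_t$ for $t/2\leq n\leq2t$. For $t\geq1$, the Poisson measure of this range is bounded away from $0$, and that of its complement is at most $2e^{-t/8}$. Hence
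$$
c\,e^{-2F_t}\leq e^{-F^\sharp_t}\leq e^{-F_t/2}+2e^{-t/8},\qquad\text{so that}\qquad\Phi^\sharp\asymp\Phi.
$$

\medskip

{\bf 2. Comparison with a lifted random walk.} Let $N$ be a connected graph with bounded degrees. Let $\pi:X\to N$ be a measurable surjective rough isometry, whose fibres $X_n=\pi^{-1}(n)$ have measures $\nu(n)\asymp1$. We let $J^\pi(x,y)=1$ if $d_N(\pi(x),\pi(y))\leq1$, and $J^\pi(x,y)=0$ otherwise. Let $P^\pi$ be the semigroup on $L^2(X,\mu)$ with jump kernel $J^\pi$. We claim that
\begin{equation}\label{lift}
\Phi^\pi\asymp\Phi.
\end{equation}

Let $j$ be the jump kernel of $(P^\pi)^\sharp$, that is, the density of $P^\pi_1$ off the diagonal. The jump rates of $P^\pi$ are bounded, so $P_1^\pi\geq c\,(J^\pi)^n/n!$ for every $n$, as kernels. We take $n=1+d_N(\pi(x),\pi(y))$, which is at most $C(1+d(x,y))$, and integrate along the fibres of a geodesic in $N$. This gives
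$$
j(x,y)\geq\frac{c^n}{n!}\geq c\,e^{-d(x,y)^2/5}.
$$
Let $P^0=P$ if $X$ is a graph, and $P^0=P^\sharp$ if $X$ is a manifold. Its jump kernel $J^0$ is the adjacency matrix in the first case and $p_1$ in the second. In both cases $\EE^\sharp\leq\EE^0$ and $\Phi^0\asymp\Phi$. By \eqref{loc2} and the lower bound on $j$,
\begin{equation}\label{kernels}
J^\pi\leq C\,p_1,\qquad J^0\leq C\,j.
\end{equation}
It follows that
$$
\EE^\pi\leq C\,\EE^\sharp\leq C\,\EE^0\leq C'\,(\EE^\pi)^\sharp\leq C'\,\EE^\pi .
$$
These four pure jump forms are thus comparable, and they are bounded, so their common domain is $L^2(\mu)$. By \eqref{kernels}, Theorem~\ref{main} applies to the pairs $(\EE^\pi,\EE^\sharp)$ and $(\EE^0,(\EE^\pi)^\sharp)$. It gives $F^\sharp\leq CF^\pi$ and $(F^\pi)^\sharp\leq CF^0$. Together with step 1, these two bounds prove \eqref{lift}.

\medskip

{\bf 3. Pointwise bounds.} On functions which are constant on the fibres, $P^\pi$ acts as the chain on $N$ with reversible measure $\nu$ and with jump measure $\nu(n)\nu(n')$ on the edges. Corollary~\ref{coro}~(ii) compares this chain with the standard walk on $N$, whose function $\Phi$ we denote by $\Phi^N$. By \eqref{lift},
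$$
\Phi_t(X_n,X_{n'})\asymp\Phi^N_t(\{n\},\{n'\}),\qquad n,n'\in N.
$$

Assume that $x$ and $y$ are within distance $R$ of $X_n$ and $X_{n'}$ respectively. The fibres have bounded diameter. So we may average \eqref{loc1} over them and use \eqref{time}, which gives for $t\geq1$
$$
c\,e^{-2F_t(X_n,X_{n'})}\leq p_t(x,y)\leq C\,e^{-\frac23F_t(X_n,X_{n'})}.
$$
Thus $1+|\log p_t(x,y)|\asymp1+F_t(X_n,X_{n'})$. If moreover $d(x,y)\leq Rt$, then this quantity is at most $Ct$ by \eqref{loc2}, so the truncation in $\Phi$ has no effect on its order of magnitude. Under these conditions, and with constants depending on $R$, we conclude that
\begin{equation}\label{net}
1+|\log p_t(x,y)|\asymp\Phi^N_t(\{n\},\{n'\}).
\end{equation}

\medskip

{\bf 4. Conclusion.} We discretise as in \cite{kanai}. Let $N$ be a maximal $\rho$-separated subset of $X$, with $\rho=\ell(\ell+1)$. Then $\phi(N)$ is $1$-separated, and every point of $\tilde X$ is at bounded distance from it. We join two points of $N$ when their distance is at most $3\rho$. This defines a connected graph with bounded degrees, whose distance is comparable to the restriction of $d$.

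Let $\pi(x)$ be the point of $N$ nearest to $x\in X$. Let $\tilde\pi(\tilde x)$ be the point $n\in N$ for which $\phi(n)$ is nearest to $\tilde x\in\tilde X$. Ties are broken by an enumeration of $N$. Both maps are measurable surjective rough isometries onto $N$. Their fibres have bounded diameter and contain open balls of radius $1/2$, so steps 2 and 3 apply to both of them.

Now let $t\geq1\vee d(x,y)$, $n=\pi(x)$ and $n'=\pi(y)$. Then $\tilde d(\phi(x),\phi(y))\leq2\ell t$, and the points $\phi(x)$ and $\phi(y)$ are at bounded distance from the fibres of $\tilde\pi$ over $n$ and $n'$. By \eqref{net}, both $1+|\log p_t(x,y)|$ and $1+|\log\tilde p_t(\phi(x),\phi(y))|$ are comparable to $\Phi^N_t(\{n\},\{n'\})$. This proves the theorem. \hfill$\Box$

\bigskip

\end{document}
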